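\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,algorithm,cite}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\plog}{\operatorname{polylog}}

\begin{document}
\title{Computing Linear Transformations with Unreliable Components at Sublogarithmic Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many unreliable gates are needed to compute a binary linear transformation with $L$ inputs and $K$ outputs. The ENCODED technique of Yang, Grover and Kar uses $\Theta(LK)$ operations whatever the matrix. Von Neumann's method turns a noiseless circuit of size $S$ into a reliable one of size $O(S\log S)$. We prove that $O(L\log L+S\log S/\log\log S)$ gates suffice. The bound holds for every circuit, linear or not, and for every input, and it uses no noiseless encoder or decoder. The redundancy is therefore $o(\log S)$ whenever $S/L\to\infty$. For dense matrices we also reduce the cost of ENCODED by a factor of $\log K+(\log L)^{1/2-\gamma}$, for any fixed $\gamma>0$, apart from an unavoidable term $L\log L$. Whether $O(L\log L+S)$ gates always suffice remains open.
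\end{abstract}

\section{Introduction}
Devices that are made smaller or run at lower energy make more errors, and a circuit built from them must spend extra gates on correction. The classical measure of this expense is the \emph{redundancy}: the number of noisy gates needed to compute a function reliably, divided by the number $S$ of noiseless gates needed to compute it. Von Neumann's repetition method bounds the redundancy by $O(\log S)$ \cite{vN,DO,Pip}. The parity of $L$ bits needs $\Omega(L\log L)$ noisy gates \cite{PST,GG,RS}, so this bound cannot be improved for all functions. The lower bound, however, charges only for reading the inputs. It does not say that a gate deep inside a large circuit has to cost $\log S$.

Yang, Grover and Kar \cite{YGK} considered the map $\mathbf{x}\mapsto\mathbf{xA}$, where $\mathbf A$ is a fixed $L\times K$ binary matrix. Their ENCODED technique encodes the matrix with a low-density parity-check (LDPC) code and places noisy decoders inside the computation. It takes $O(L)$ operations per output bit, a constant multiple of the cost of the schoolbook algorithm. It gains nothing when $\mathbf A$ has a smaller noiseless circuit, for instance because it is sparse or is a product of sparse matrices. For such matrices the general bound has remained $O(S\log S)$.

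In this paper we show that every noiseless circuit with $L$ inputs and $S$ gates has a reliable counterpart with
\begin{equation}\label{eq:main}
O\!\left(L\log L+\frac{S\log S}{\log\log S}\right)
\end{equation}
noisy gates (Theorem~\ref{thm:main}). To our knowledge, this is the first bound that improves on repetition for all circuits of superlinear size. The same tools give a bound for dense matrices that improves on ENCODED and is optimal for a wide range of shapes (Theorem~\ref{thm:dense}).

Section~\ref{sec:model} gives the model and the published results that we use. Section~\ref{sec:codes} introduces the two codes on which the construction rests. Section~\ref{sec:results} states and proves the theorems. The basic properties of the codes are proved in the appendices.

\subsection{Related Work}
Pippenger \cite{Pip} obtained constant redundancy for almost all Boolean functions. By combining tables of partial sums with LDPC codes, he also saved a logarithmic factor for dense matrices of certain shapes \cite[Theorem 4.4]{Pip}. The saving of $\log K$ in Theorem~\ref{thm:dense} is his method, and the new part of that theorem concerns $K=L^{o(1)}$. Such table methods do not apply to an arbitrary given circuit.

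Spielman \cite{Sp1} allowed the inputs and outputs to be encoded, and simulated parallel machines with polylogarithmic overhead and very small failure probability. In that model Romashchenko \cite{Rom} multiplies the number of processors by $O(\log n/\log\log n)$ and the time by $O(\log\log n)$. His bound on the number of operations thus still has a factor $\log n$. The possibility of constant overhead with encoded inputs is raised in \cite{Sp1,Got,KZ}. Krishna and Z\'emor \cite{KZ} show that codes of constant rate and growing distance do not allow individual gates to be simulated in constant depth. Our construction does not proceed gate by gate. Faults placed by an adversary, which we do not treat, are studied in \cite{ABGNV}.

Many of our ingredients are borrowed. The outer code is Spielman's product of Reed--Solomon codes \cite{Sp1}. Routing such encoded data through Bene\v{s} networks appears in \cite{DIK}, and multiplying interpolated operands appears in \cite{Yu}. The inner code is a truncated form of the cascade in \cite{Sp2}, decoded as in \cite{SS} after every operation, as in \cite{YGK}. Its analysis by connected clusters follows \cite{KP,Got}. Sharing work among identical subproblems goes back to \cite{Lup,Uhl}, checking by a random linear map to \cite{Fre}, repeating a step after a failed check to \cite{Sch}, and classifying wires by dyadic scale to \cite{Val77}. The new step is Proposition~\ref{prop:perm}, which permutes encoded bits at sublogarithmic cost per bit.

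\section{System Model and Problem Formulation}\label{sec:model}
\subsection{Circuit Model}
\begin{definition}[Gate model]
Noisy circuits are acyclic and consist of two-input AND and XOR gates and three-input majority gates. Inputs, wires and the constants $0,1$ are noiseless, and fan-out is unrestricted. Each gate is \emph{faulty} with probability at most $\epsilon$, independently of the others. A faulty gate may output any value, chosen with knowledge of the input and of all faults.
\end{definition}
Gate Model I of \cite{YGK}, in which a faulty gate flips its output, is a special case. The number of gates is the number of operations counted there. As in \cite{YGK}, the circuit is designed offline and without noise.

Every failure event below is determined by the set of faulty gates and by some random design choices, which are fixed at the end. No such event depends on the input. Events that involve disjoint sets of gates and of design choices are independent.

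\subsection{Problem Statement}
Let $f:\{0,1\}^L\to\{0,1\}^K$ be computed by a noiseless circuit with $S$ two-input gates. We assume that every input is used and that the outputs are distinct gates, so $L\le2S$ and $K\le S$.
\begin{problem}\label{prob}
Minimize the number of gates of a noisy circuit for $f$ in which, for every input, every output bit is wrong with probability at most $p_{\rm tar}$.
\end{problem}
In Gate Model I the last gate forces $p_{\rm tar}\ge\epsilon$. We will attain
\begin{equation}\label{eq:ptar}
p_{\rm tar}=\epsilon+O(\epsilon^2)+1/S.
\end{equation}
Logarithms are binary, and $\ell=\lceil\log S\rceil$. The symbol $\tO$ hides a fixed power of $\log\ell$. Throughout, $\epsilon$ is below a small absolute constant and $\ell$ is large.

\subsection{Technical Preliminaries}
\begin{lemma}[Repetition \cite{vN,DO,Pip}]\label{lem:rep}
For every noiseless circuit with $m$ gates and every $t\ge1$, there is a noisy circuit with $O(tm)$ gates that has the same input wires. For each output bit it provides a \emph{cable}, consisting of an odd number $O(t)$ of wires, and one further wire, the \emph{tap}. Outside an event of probability at most $\epsilon m2^{-t}$, the majority of every cable is correct, and a tap is wrong only if an event of probability $O(\epsilon)$ occurs among gates private to that tap.
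\end{lemma}
We recall the construction. Each gate is applied wire by wire to cables of width $t'=\Theta(t)$. A layer of constant-size majority votes then reduces the fraction of wrong wires from $2\theta$ to $\theta/2$, for a fixed $\theta$. The stage fails if more than $\theta t'/2$ of its constant-size subcircuits contain a fault. This has probability at most $2^{t'}(O(\epsilon))^{\lfloor\theta t'/2\rfloor+1}$. A tap is produced by such layers of geometrically decreasing width.

We call the circuit of Lemma~\ref{lem:rep} a \emph{worker} of \emph{strength} $t$, and say that it \emph{fails} when the exceptional event occurs. The value of a cable is the majority of its wires, so it is always defined. A worker reads a cable by computing this majority inside its protected circuit. Unless we say otherwise, the strength is logarithmic in the size and the failure probability is at most $\epsilon$.

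We also use the following results.
\begin{itemize}
\item \textbf{(P1)} Reed--Solomon codes of length $k$ over $\F_k$ can be encoded, and decoded up to half their distance, by Boolean circuits of size $k\plog k$ \cite{Jus,Sar,Sp1}.
\item \textbf{(P2)} Every permutation of $X_1\times\dots\times X_J$ is a product of $2J-1$ permutations that change only coordinate $1,2,\dots,J,\dots,2,1$, respectively \cite{Ben}. For $|X_i|=2$ this is the Bene\v{s} network.
\item \textbf{(P3)} There are sorting networks on $m$ keys of depth $O(\log^2m)$ \cite{Bat}. There is a universal circuit of size $O(g\log g)$ that, given a program of $O(g\log g)$ bits, computes all gate values of any circuit with $g$ gates \cite{Val76}.
\item \textbf{(P4)} Over $\F_2$, an $N\times N^{0.172}$ matrix can be multiplied by an $N^{0.172}\times N$ matrix with a bilinear algorithm of size $N^2\plog N$ \cite{Cop,Wil}. By the transposition principle \cite{BCS}, a fixed $N\times r$ matrix with $r\le N^{0.172}$ can then be applied to $N$ row vectors with $N^2\plog N$ gates. Also, for each $\gamma>0$ there is an integer $a$ such that a $u\times u$ matrix can be applied to $u^a$ vectors with $O(u^{a+1+\gamma})$ gates \cite{LR}.
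\item \textbf{(P5)} Let $d=400$. There is $\alpha_0>0$ such that, for all large even $n$, some $(d,2d)$-regular bipartite graph with $n$ left and $n/2$ right vertices has the following property: every left set $U$ with $|U|\le\alpha_0n$ has at least $0.995\,d|U|$ neighbors \cite[Theorem 8.7]{RU}.
\item \textbf{(P6)} Let $Y_1,\dots,Y_n\ge0$ be functions of independent random variables, each of which is an argument of at most $\mu$ of the functions. Then $\E\prod_iY_i^{1/\mu}\le\prod_i(\E Y_i)^{1/\mu}$ \cite{Fin}.
\end{itemize}

\section{Computation with Two Codes}\label{sec:codes}
\subsection{The Outer Code}
\begin{lemma}\label{lem:outer}
Let $k$ be a large power of two and $b=(k/8)^2$. There is a format, called a \emph{word}, that holds $b$ bits, one in each of $b$ \emph{lanes}. The operations below use groups of workers called \emph{banks}, each of which \emph{breaks down} with probability at most $2^{-k}$. If no bank breaks down, the following hold.

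(a) Constant words, the lanewise AND or XOR of two words, and the exchange of lanes whose indices differ in a given bit are computed exactly with $b\plog k$ gates.

(b) At the same cost, one worker \emph{unloads} a word onto $b$ taps.

(c) At the same cost, $b$ wires are \emph{loaded} into a word by a gadget whose first worker is called the \emph{dealer}. The result is always a word, and it holds the right bits unless the dealer fails. More generally, a dealer of strength $t\le k$ may apply an $m$-gate circuit to the contents of some words and load the result. If the words read and written hold $n$ bits in all, this costs $t(m+n)\plog k$ gates.

(d) For $n\ge b$, a fixed permutation of $n$ stored bits is applied exactly with $n\log n\plog k$ gates. A circuit of depth $d$ with $n$ inputs and gates is evaluated exactly on stored bits with $dn\plog(kn)$ gates.
\end{lemma}
\begin{IEEEproof}
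See Appendix~\ref{app:outer}.
\end{IEEEproof}

The \emph{main code} is the one with $8\ell\le k<16\ell$, so that $b=\Theta(\ell^2)$. Words belong to the main code unless we say otherwise. We argue as though none of its banks breaks down, and account for this event in Section~\ref{sec:proof}.

We will often treat $\Lambda$ \emph{instances} of a task together, where $\Lambda\ge b$ is a power of two. Each word then holds the same variable of $b$ instances. A circuit common to all instances costs $\tO(1)$ per gate and instance, and its wiring is free. The next lemma lets every instance have its own matrix, at a cost below one gate per entry.

\begin{lemma}\label{lem:matrix}
Suppose that each of $\Lambda$ instances has a stored vector in $\F_2^m$ and its own fixed $m\times r$ matrix. All the products can be computed exactly, provided that no bank breaks down, at the following cost per instance.

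(a) $\tO(m+mr/\ell^{0.1})$, if $m\ge\ell$ and $\Lambda\ge2^{\ell^{0.9}}$.

(b) $\tO(u^{1+\gamma})$, if $m=r=u=\lceil\ell^{(1-\gamma)/2}\rceil$ for a fixed $\gamma\in(0,1/2)$ and $\Lambda\ge2^{\ell/3}$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:matrix}.
\end{IEEEproof}

\subsection{The Inner Code}
The second code supports only linear operations, but its overhead is constant.

\begin{lemma}\label{lem:inner}
There is $\alpha>0$ such that, for every large power of four $v$, there is a systematic binary linear code of dimension $v$ and length $2v$ with an encoder of $O(v)$ XOR gates and a \emph{correction rule} with the following properties. Each output bit of the rule depends on $O(1)$ input bits, and each input bit affects $O(1)$ output bits. The rule commutes with the addition of codewords. It maps an error vector of weight $e\le\alpha\sqrt v$ to one of weight at most $e/20$.
\end{lemma}

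\begin{definition}[Network of steps]
A network consists of \emph{sites}, each of which carries one bit and has an ideal value. Some sites are \emph{sources}, and the others are produced by \emph{steps}. A step reads one or two vectors of $2v$ earlier sites whose ideal values are codewords. It adds the vectors and applies the correction rule, using a separate constant-size circuit for each of its $2v$ new sites. Every site occurs at most twice in the vectors that are read.

Sites are \emph{faulty} independently, with probability $O(\epsilon)$. A faulty site has an arbitrary value. Any other site has its ideal value if it is a source, and is computed correctly from the sites it reads otherwise. A \emph{terminal} vector is one whose ideal value is a codeword and whose sites are read by no step. It is \emph{decoded} by applying the correction rule $\log v$ more times without faults.
\end{definition}

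\begin{lemma}\label{lem:cluster}
There is $\beta>0$ such that, in a network with $n$ sites, a given terminal vector is decoded to its ideal value outside an event of probability at most $n2^{-\beta\sqrt v}$. This event depends only on which sites are faulty.
\end{lemma}
Lemmas~\ref{lem:inner} and~\ref{lem:cluster} are proved in Appendix~\ref{app:inner}. We refer to a possibly corrupted codeword of this code as an \emph{inner word}.

\subsection{Intuition}
Computing on words is cheap, but it combines only bits in the same lane. An arbitrary circuit has arbitrary wiring, and bringing the right bits together by Lemma~\ref{lem:outer}(d) costs at least $\ell$ gates per bit. That is no better than repetition. The central task is therefore to permute stored bits.

By (P2), a permutation of $2^\ell$ bits factors into $O(\ell/\log\ell)$ stages, each of which permutes groups of about $\sqrt\ell$ bits. There are so few permutations of $\sqrt\ell$ bits that a typical one recurs many times in a stage. If we collect groups that need the same permutation and transpose them, the permutation becomes a rewiring of whole codewords, which is free. With short inner words, a stage then costs $O(1)$ gates per bit.

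Short words are lost far more often than once in $S$ trials, so we treat the result as a guess. In the main code we check blocks of the guess with a hash and recompute the few that are wrong. Lemma~\ref{lem:matrix} makes this cheaper than producing the guess.

\section{Main Results on Computing with Unreliable Gates}\label{sec:results}
\subsection{Statement of the Results}
\begin{theorem}[Sublogarithmic redundancy]\label{thm:main}
There is an absolute constant $\epsilon_0>0$ with the following property. If $\epsilon\le\epsilon_0$ and $f:\{0,1\}^L\to\{0,1\}^K$ has a noiseless circuit with $S\ge4$ gates, then Problem~\ref{prob} has a solution with error probability \eqref{eq:ptar} and
\[
O\!\left(L\log L+\frac{S\log S}{\log\log S}\right)
\]
gates. In particular, this holds for $f(\mathbf x)=\mathbf{xA}$ and any noiseless circuit that computes it.
\end{theorem}

\begin{corollary}\label{cor}
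(a) If $L=o(S)$, then $o(S\log S)$ noisy gates suffice.

(b) Suppose that $\mathbf A$ has a column of weight $\Omega(L)$ and a noiseless circuit of size $O(L\log\log L)$. In Gate Model I, for fixed $\epsilon\in(0,\epsilon_0]$ and $p_{\rm tar}=1/3$, the optimal number of noisy gates is $\Theta(L\log L)$.
\end{corollary}
Both upper bounds are immediate from Theorem~\ref{thm:main}. The lower bound in (b) is the parity bound of \cite{PST}.

\begin{theorem}[Dense matrices]\label{thm:dense}
Fix $\gamma\in(0,1/2)$. Let $\epsilon\le\epsilon_0$, $L,K\ge2$ and $L\ge\log^2K$. Every $L\times K$ binary linear transformation can be computed with error probability $\epsilon+O(\epsilon^2)+1/(LK)$ using
\begin{equation}\label{eq:dense}
\mathscr N_{\text{per-bit}}=O\!\left(\frac{L\log L}{K}+\frac{L}{\log K+(\log L)^{1/2-\gamma}}\right)
\end{equation}
gates per output bit. In Gate Model I with fixed $\epsilon>0$ and $p_{\rm tar}=1/3$, almost all matrices require
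\[
\mathscr N_{\text{per-bit}}=\Omega\!\left(\frac{L\log L}{K}+\frac{L}{\log(LK)}\right).
\]
\end{theorem}
\begin{remark}
The two bounds agree when $K\ge L^{\Omega(1)}$ and when $K\le(\log L)^{3/2-\gamma}$. The bound \eqref{eq:dense} is $o(L)$ whenever $K/\log L\to\infty$, whereas ENCODED uses $\Theta(L)$ operations per output bit.
\end{remark}

\subsection{A Fast but Fallible Permutation}\label{sec:base}
\begin{definition}[Router]
Let each of $\Lambda\ge2^{\ell^{0.9}}$ instances consist of $2^R$ stored bits and have its own fixed permutation of them. An $(R,\lambda)$-\emph{router} provides, for every such collection, a gadget from words to words with $O(R/\log\ell)$ gates per bit. Each instance has a random set $D$ of bits, called its \emph{damage}, which is determined by the faults and design choices of the gadget. Every bit outside $D$ reaches its destination unchanged, and
\begin{equation}\label{eq:router}
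\E\,2^{|D|/\lambda}\le1+2^{-10R}.
\end{equation}
\end{definition}

Let $w$ be the power of two in $[\sqrt\ell,2\sqrt\ell)$, and put
\[
J=\lceil\log^c\ell\rceil,\qquad R_0=J\log w.
\]
The constant $c\ge2$ is chosen so that every term $\tO(1)$ in this subsection and the next is at most $J$. The exponents hidden in those terms do not depend on $c$.

\begin{lemma}\label{lem:base}
There is an $(R_0,\lambda)$-router with $\lambda=\ell^{o(1)}$.
\end{lemma}
\begin{IEEEproof}
Put $\tau=100R_0$, and let $v$ be the least power of four with $\beta\sqrt v\ge\tau$. Then $v=\plog\ell$, so $v$ divides $w$. The instances that occupy a given lane form a \emph{population}. Bits will move only within their population.

\subsubsection{Construction}
We first describe a \emph{transposition}. Its input is $v$ inner words whose messages are the rows of a $v\times v$ matrix. Add copy gates to the encoder of Lemma~\ref{lem:inner}, so that its fan-out is at most two and its outputs are not read internally. Run this encoder on inner words in place of bits, making each gate a step. The ideal values of the $2v$ resulting inner words form an array whose rows and columns are all codewords. The $v$ columns in message positions encode the columns of the matrix. Pass each of them through one more step. The total cost is $O(v^2)$.

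Working lanewise in the main code, encode the data so that each inner word holds the same position of $v$ instances. Add $w\cdot w!$ spare inner words to each population, and unload everything.

Identify the positions of an instance with $\{1,\dots,w\}^J$. By (P2), its permutation has $2J-1$ stages. Each stage permutes the $w$ bits of every fiber along one coordinate. Call the permutation of a fiber its \emph{type}. A stage is carried out by four layers of transpositions.
\begin{enumerate}
\item Transpose, so that each inner word holds $v$ bits of one fiber of one instance.
\item Divide the fibers of the population into batches of $v$ fibers of equal type. Complete the last batch of each type with spare inner words. Transpose, so that each inner word holds the same position of the $v$ fibers in a batch. Apply the type by rewiring inner words.
\item Undo the transpositions of layer 2.
\item Undo the transpositions of layer 1.
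\end{enumerate}

An inner word that has drifted far from the code could corrupt all the others that it later meets. To limit this, we use \emph{refreshers}. They are built from Lemma~\ref{lem:outer} with the least power of two $k'\ge\tau$ in place of $k$, and so have $b'=(k'/8)^2$ lanes. A refresher takes one inner word from each of $b'$ populations. It loads them with one dealer per coordinate, decodes and re-encodes them lanewise, and unloads them with one worker per coordinate. Unless one of its banks breaks down, what it unloads in each lane is a codeword, whatever it received.

A refresher costs at most $J'=\plog\tau$ gates per bit. We refresh all inner words after every $J'$ layers, which divides the layers into \emph{segments}. After the last segment, we load the inner words into the main code, with one dealer per coordinate and one population per lane, and decode them there.

\subsubsection{Error probability analysis}
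Fix a population. Within a segment it passes through a network of steps. The sources are taps, and their ideal values are the codewords that were unloaded. A source is faulty if its worker fails or its tap event occurs. A step site is faulty if its circuit contains a faulty gate. A terminal site is also faulty if the dealer that loads it fails. Each of these workers and dealers serves only one site of the population, so site faults are independent.

Let $y$ be an inner word at the end of a segment. Its \emph{cone} consists of the transpositions and source words of that segment on which it depends. The cone has at most $v^{J'}$ source words and $O(J'v^{J'+2})$ sites. Call $y$ \emph{bad} if the event of Lemma~\ref{lem:cluster} occurs in its cone, or if a bank breaks down in a refresher that reads $y$ or supplies a source word of its cone. Since $J'\log v=\plog\tau$, the probability that $y$ is bad is at most
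\[
v^{J'}\tau^{O(1)}2^{-\tau}\le2^{-\tau/2}.
\]

If $y$ is not bad, the message decoded from it is the intended rearrangement of the messages held at the start of the segment. This is so whether or not those messages were correct. We may therefore take $D$ to be the set of bits of an instance that lie in a bad word at the end of some segment.

Counted over all segments, at most $8J2^{R_0}\le2^{2R_0}$ terminal words contain bits of the instance. If $Z$ of them are bad, then $|D|\le vZ$. The fault status of one gate influences the badness of at most $\mu=v^{J'}+1$ words of the population. Apply (P6) with $Y_i=2$ when the $i$th word is bad and $Y_i=1$ otherwise. This gives
\[
\E\,2^{Z/\mu}\le(1+2^{-50R_0})^{2^{2R_0}}\le1+2^{-10R_0}.
\]
Thus \eqref{eq:router} holds with $\lambda=v\mu=2^{\plog\tau}$. This is $\ell^{o(1)}$, because $\log\tau=O(\log\log\ell)$.

\subsubsection{Computational complexity analysis}
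The spare words at most double the data, since $w\cdot w!\le\Lambda/b$. Per bit, the layers cost $O(J)$, the refreshers cost $O(J/J')\cdot J'$, and entering and leaving the inner code costs $\tO(1)$. The total is $O(J)=O(R_0/\log\ell)$.
\end{IEEEproof}

\subsection{Checking and Repairing}\label{sec:repair}
Let $h=\lceil\ell^{1/20}\rceil$, and let $m$ be the power of two in $[\ell^2,2\ell^2)$.

\begin{lemma}\label{lem:repair}
Suppose that an $(R,\lambda)$-router exists, where $R_0\le R\le\ell$ and $1\le\lambda\le\ell^{1/100}$. Let each of $\Lambda\ge2^{\ell^{0.9}}$ instances consist of $m$ blocks of $2^R$ bits, every block having its own permutation. These permutations can be applied with $O(R/\log\ell)$ gates per bit, so that the damage $D$ of an instance satisfies
\[
\Pr[D\ne\emptyset]\le2^{-35hR},\qquad
\E\,2^{|D|/(2\lambda)}\le1+2^{-17hR}.
\]
\end{lemma}

\begin{algorithm}[t]
\caption{Check and repair (shown for one instance)}\label{alg:repair}
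\textbf{INPUT}: Blocks $x_1,\dots,x_m\in\F_2^{2^R}$.\\
\textbf{DESIGN}: Fixed permutation matrices $P_1,\dots,P_m$, and independent uniformly random $2^R\times r$ binary matrices $H_1,\dots,H_m$, where $r=\lceil36hR(\lambda+1)\rceil$.
\begin{enumerate}
\item For each $i$, use a separate router to obtain a guess $y_i$ for $x_iP_i$.
\item Compute $y_iH_i$ and $x_i(P_iH_i)$ by Lemma~\ref{lem:matrix}. Flag $i$ if they differ.
\item Use a sorting network to move the flagged records $(i,x_i,y_i)$ to the front.
\item For each of the first $4h$ records, form the $i$th unit vector of length $m$. By Lemma~\ref{lem:matrix}, multiply it by the matrix whose rows are the Bene\v{s} switch settings of $P_1,\dots,P_m$. Send $x_i$ through a Bene\v{s} network with these settings, and replace $y_i$ by the result.
\item Reverse the exchanges of step 3.
\end{enumerate}
\textbf{OUTPUT}: $y_1,\dots,y_m$.
\end{algorithm}

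\begin{IEEEproof}
We use Algorithm~\ref{alg:repair}. Steps 2--5 are carried out in the main code and are exact.

The damages $D_1,\dots,D_m$ of the guesses are independent of one another and of the matrices $H_i$. By \eqref{eq:router},
\[
\Pr[D_i\ne\emptyset]\le\frac{2^{-10R}}{2^{1/\lambda}-1}\le2\lambda2^{-10R}\le\frac{2^{-9R}}{m}.
\]
Consider three kinds of events.
\begin{itemize}
\item More than $4h$ of the sets $D_i$ are nonempty. This has probability at most $2^{-36hR}$.
\item For a given $i$, we have $|D_i|>36hR\lambda$. By \eqref{eq:router} and Markov's inequality, this has probability at most $2\cdot2^{-36hR}$.
\item For a given $i$, we have $|D_i|\le36hR\lambda$, but $H_i$ annihilates a nonzero vector supported on the destinations of $D_i$. This has probability at most $2^{36hR\lambda-r}\le2^{-36hR}$.
\end{itemize}
Their union $B$ has probability at most $(1+3m)2^{-36hR}\le2^{-35hR}$.

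Outside $B$, exactly the wrong guesses are flagged, and there are at most $4h$ of them. All are repaired, so we put $D=\emptyset$. On $B$ we put $D=\bigcup_iD_i$, which is valid because a block is only ever replaced by its correct value. The Cauchy--Schwarz inequality gives
\begin{align*}
\E\,2^{|D|/(2\lambda)}&\le1+\sqrt{\Pr[B]\,(1+2^{-10R})^m}\\
&\le1+2^{-17hR}.
\end{align*}

It remains to count gates per bit. Step 1 costs $O(R/\log\ell)$. Step 2 costs $\tO(1+r/\ell^{0.1})$. Steps 3 and 5 cost $\tO(1)$ by (P3). The matrix in step 4 has $m$ rows and $O(R2^R)$ columns, so the $4h$ products cost $\tO(hR/\ell^{0.1})$. The Bene\v{s} networks cost $\tO(hR/m)$. Steps 2--5 together cost $\tO(1)+\tO(R\ell^{-0.04})$, which is $O(R/\log\ell)$ because $R\ge R_0$.
\end{IEEEproof}

\begin{proposition}\label{prop:perm}
Any fixed permutation of $n$ bits stored in words, where $b\le n\le S^2$, can be applied with $O(n\ell/\log\ell)$ gates. If no bank of the main code breaks down, the result is correct outside an event of probability at most $S^{-30}$.
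\end{proposition}
\begin{IEEEproof}
We first show that an $(R,\lambda)$-router as in Lemma~\ref{lem:repair} yields an $(hR,2\lambda)$-router. By (P2), a permutation of $2^{hR}$ bits has $2h-1$ stages, each of which permutes blocks of $2^R$ bits. Divide the blocks of each stage into groups of $m$, and apply Lemma~\ref{lem:repair} separately to each group. The cost is $O(hR/\log\ell)$ per bit.

There are at most $2^{hR}$ groups in all, and their damages are independent. A bit that lies in none of these damages arrives unchanged. Their union $D$ satisfies
\[
\E\,2^{|D|/(2\lambda)}\le(1+2^{-17hR})^{2^{hR}}\le1+2^{-10hR},
\]
as required.

Start from Lemma~\ref{lem:base} and apply this construction $19$ times. We obtain an $(R,\ell^{o(1)})$-router with $R=h^{19}R_0=\tO(\ell^{0.95})$. Since $hR\ge\ell$, one more application of Lemma~\ref{lem:repair} leaves an instance undamaged except with probability $2^{-35\ell}$.

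Now pad $n$ to a power of two. If $n\le2^{\ell^{0.99}}$, use Lemma~\ref{lem:outer}(d), which costs $\tO(\ell^{0.99})$ per bit. Otherwise, (P2) splits the permutation into $O(\ell/R)$ stages, each of which changes only $R$ address bits.

For a given stage, these $R$ bits and $\log m$ further address bits describe a position within an instance. The remaining bits index $n/(m2^R)\ge2^{\ell^{0.9}}$ instances. We need the lane index to be among the remaining bits. If it is not, we first exchange it with $\log b$ of the address bits that the stage does not change. This acts separately on sets of $b^2$ stored bits, so by Lemma~\ref{lem:outer}(d) it costs $\tO(1)$ per bit. Then we apply Lemma~\ref{lem:repair} and restore the layout.

The total cost is $O(\ell/R)\cdot O(R/\log\ell)$ per bit. A union bound over the stages and instances completes the proof.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
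For bounded $S$, the majority of three taps from independent workers suffices. So let $S$ be large. Add copy gates to make the fan-out at most two, which multiplies the size by a constant.

Let $v$ now be the least power of four with $\beta\sqrt v\ge8\ell$, and put $G=bv=\Theta(\ell^4)$. Divide the inputs, and then the gates in topological order, into \emph{chunks} of $G$, padding where necessary. We produce the values of all chunks, in order, as contents of words.

\subsubsection{Reading the inputs}
Split an input chunk into $b$ groups of $v$ bits. Encode each group in the inner code by a worker of strength $8\ell$. This costs $O(\ell)$ per input, because the encoder has linear size. Load the taps, with one group per lane and one dealer per coordinate, and decode lanewise.

Suppose that the worker of a group does not fail. Its $2v$ loaded bits are then sources with independent faults, caused by tap events or failing dealers. By Lemma~\ref{lem:cluster}, the group is read correctly except with probability $O(v)2^{-8\ell}$.

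All inputs together cost $O((L+G)\ell)$. This is $O(L\log L+S)$, since $L\log(S/L)\le S$.

\subsubsection{Moving values between chunks}
Make the chunks, in order, the leaves of a binary tree of depth $O(\ell)$. Assign each wire between two chunks to their lowest common ancestor. The wire then runs from the left subtree of that node to its right subtree.

Once its values are known, a chunk arranges its outgoing values into one packet for each ancestor, padded to a whole number of words. This costs $\tO(G)$ by Lemma~\ref{lem:outer}(d). A chunk receives its incoming values in packets padded in the same way.

At each node, add padding so that the packets sent and the packets received have equal total length. The conversion of the former into the latter is then a fixed permutation. Apply it by Proposition~\ref{prop:perm}, after the left subtree has been evaluated and before the right subtree is begun.

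The padding is $O(\ell b)=O(G)$ per chunk, so the lengths of all these permutations sum to $O(S)$. Their total cost is $O(S\ell/\log\ell)$.

\subsubsection{Evaluating a chunk}
A chunk may be entirely sequential, so Lemma~\ref{lem:outer}(d) is too expensive for it. Divide it into $p=\lceil8\sqrt\ell\rceil$ consecutive \emph{pieces} of at most $g=\lceil G/p\rceil$ gates. Keep a guess for the value of every gate, initially zero. A piece is \emph{consistent} if the guess for each of its gates agrees with the current values of that gate's operands. Perform the following round $2p$ times.
\begin{enumerate}
\item Find the first inconsistent piece. Select the values entering it and its program for the universal circuit (P3).
\item Let a dealer of strength $\sqrt\ell+O(\log\ell)$ evaluate the universal circuit and load the $g$ results.
\item Overwrite the guesses of that piece with the results. If every piece was consistent, change nothing.
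\end{enumerate}
Steps 1 and 3 are circuits of size $\tO(G)$ and depth $\tO(1)$. By Lemma~\ref{lem:outer}(d), they are performed exactly at cost $\tO(G)$. Step 2 costs $\tO(g\sqrt\ell)$. The chunk therefore costs $\tO(G\sqrt\ell)$, and all chunks together cost $\tO(S\sqrt\ell)$.

The number of leading consistent pieces never decreases. Until it reaches $p$, it increases in every round whose dealer does not fail. When it reaches $p$, all guesses are correct. The dealers fail independently, each with probability at most $2^{-\sqrt\ell}$. More than $p$ of them fail with probability at most $2^{2p}2^{-p\sqrt\ell}\le2^{-7\ell}$.

\subsubsection{Delivering the outputs}
Unload every word that contains an output bit three times, by separate workers. Feed the three taps for that bit to a majority gate. This costs $\tO(S)$. If the word is correct, each tap is wrong only on an event of probability $O(\epsilon)$, and the three events are independent. The output is then wrong only on an event of probability $\epsilon+O(\epsilon^2)$.

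\subsubsection{Error probability and total cost}
The number of gates satisfies \eqref{eq:main} for every choice of the matrices $H_i$. There are $O(S\ell)$ banks in the main code, and each breaks down with probability at most $2^{-8\ell}$. Take the union of these breakdowns with the exceptional events for the inputs, the permutations and the chunks. Its probability, over the faults and the matrices $H_i$, is less than $1/S$.

This event does not depend on the input. Hence some fixed choice of the matrices keeps its probability below $1/S$, and that choice works for all inputs. This proves \eqref{eq:ptar}. \hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{thm:dense}}
Put $S=LK$, which we may assume large, and take $v$ as in Section~\ref{sec:proof}. Outputs are delivered as in that section.

\subsubsection{The case $\log K\le\ell^{1/2-\gamma}$}
Here $\ell=O(\log L)$. Read the inputs as above, at cost $O(L\ell)$. Divide them into instances of $u=\lceil\ell^{(1-\gamma)/2}\rceil$ bits each, and divide the columns of $\mathbf A$ into blocks of $u$. There are at least $2^{\ell/3}$ instances.

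For each block of columns, Lemma~\ref{lem:matrix}(b) computes the contribution of every instance. Add the contributions, first word by word and then across lanes by $\log b$ lane exchanges. The cost is $\tO(Lu^\gamma+LK/u^{1-\gamma})$. Since $(1-\gamma)^2/2>1/2-\gamma$, this gives \eqref{eq:dense}.

\subsubsection{The case $\log K>\ell^{1/2-\gamma}$}
We follow the table method of \cite{Pip}. Pad each row of $\mathbf A$, divide it into blocks of $v$ bits, and encode every block in the inner code. Divide the inputs into groups of $u=\lfloor\frac12\log K\rfloor$. The contribution of a group to an encoded output block is a codeword, and each of its coordinates is one of the $2^u$ parities of the group.

For each such parity $z$, a worker of strength $8\ell$ supplies on taps the encoding of $(z,\dots,z)$. These workers cost $O(\ell v2^u)=O(K)$ per group. A binary tree of steps copies this inner word until its leaves contain as many sites of ideal value $z$ as are needed. The trees cost $O(K+v2^u)=O(K)$ per group. Assemble each contribution from these sites, using every site at most once, and add it to the accumulator of its output block by a step.

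Finally, load the accumulators, one per lane, and decode them. Apply Lemma~\ref{lem:cluster} to each accumulator in turn, counting a failing dealer as a fault at the site it loads. All accumulators are correct except with probability $1/S$. The cost is $O(LK/\log K)+\tO(K)$. The second term is absorbed, because $L/\log K\ge\log K>\ell^{1/2-\gamma}$.

\subsubsection{The lower bound}
There are $2^{O(n\log(LK))}$ circuits with $n\le LK$ gates, and each computes at most one matrix with error probability $1/3$. Almost all of the $2^{LK}$ matrices therefore need $\Omega(LK/\log(LK))$ gates. Almost all of them also have a column of weight at least $L/3$, and so need $\Omega(L\log L)$ gates by \cite{PST}. \hfill$\blacksquare$

\section{Conclusions and Future Work}
Is a logarithmic factor the price of every unreliable gate? Theorem~\ref{thm:main} shows that it is not. Up to constants, the full factor has to be paid only once for each input.

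The natural goal is the bound $O(L\log L+S)$, which would be optimal for every function that has an output of sensitivity $\Omega(L)$ \cite{GG}. We have neither proved nor refuted it, even for linear transformations. Corollary~\ref{cor}(b) establishes it for such transformations when $S=O(L\log\log L)$.

The limit of our method lies in Lemma~\ref{lem:base}. A stage gains a factor of $\log w$ by sharing work among fibers of equal type, and types need not recur once $w!$ exceeds $S$. A larger saving would require a different way to permute encoded bits, although that permutation may be fallible in the sense of \eqref{eq:router}.

For dense matrices of intermediate shape, Theorem~\ref{thm:dense} leaves a gap of at most $(\log L)^{1/2+\gamma}$. Our constants are far too large for practical use, and we have not treated the permanent defects of Gate Model II in \cite{YGK}.

\appendices
\section{Proof of Lemma~\ref{lem:outer}}\label{app:outer}
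Let $\kappa=k/8$, and let $\alpha_1,\dots,\alpha_k$ be the elements of $\F_k$. For $X\in\F_k^{\kappa\times\kappa}$, let $P_X$ be the polynomial of degree less than $\kappa$ in each of two variables such that $P_X(\alpha_a,\alpha_c)=X_{ac}$ for $a,c\le\kappa$. The \emph{table} of $X$ is the $k\times k$ array $(P_X(\alpha_i,\alpha_j))$.

A word is a $k\times k$ array of field elements carried on cables. It holds $X$ if it agrees with the table of $X$ outside at most $k/10$ rows. The lanes are the pairs $(a,c)$, and bits are stored as the field elements $0$ and $1$.

A bank consists of $k$ members with disjoint gates, each of which fails with probability at most $\epsilon\le2^{-40}$. It breaks down if more than $k/20$ members fail. This has probability at most $2^k\epsilon^{k/20}\le2^{-k}$.

\emph{(a)} To multiply words that hold $X$ and $Y$, we use a column bank and then a row bank. Column worker $j$ decodes column $j$ of both words, each of which has at most $k/10$ errors. For $a\le\kappa$ it obtains $Q_a(\alpha_j)$, where
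\[
Q_a(z)=P_X(\alpha_a,z)P_Y(\alpha_a,z).
\]
It encodes these $\kappa$ values as a column of length $k$.

Let $\phi_1,\dots,\phi_\kappa$ be the Lagrange basis for $\alpha_1,\dots,\alpha_\kappa$. Apart from at most $k/20$ errors, row $i$ of the new array lists the values of $\sum_a\phi_a(\alpha_i)Q_a$. This polynomial has degree less than $k/4$. Row worker $i$ decodes it, takes its values at $\alpha_1,\dots,\alpha_\kappa$, and re-encodes them with degree less than $\kappa$. The result is row $i$ of the table of the entrywise product. Only the rows of failing workers are wrong.

Addition and copying are done in the same way. To exchange lanes, the column workers or the row workers permute their $\kappa$ values before encoding. A constant word is written by a row bank. By (P1), each worker has $k\plog k$ gates.

\emph{(b)} One worker decodes the first $\kappa$ columns.

\emph{(c)} The dealer decodes any words that it reads, performs its computation, and outputs the table of each result. If it fails, an output array is arbitrary. Two banks test whether each row and each column of the array is a codeword, and raise a flag if it is not.

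The array is then copied as in (a), except that every column worker also reads all $2k$ flags. If more than $k/20$ flags of either kind are raised, it uses the zero column instead. The flags have definite values, so all column workers that do not fail make the same decision.

A correct table is accepted. Conversely, an accepted array has at most $k/10$ rows and at most $k/10$ columns that are not codewords. Choose $\kappa$ columns that are codewords, and interpolate a table through them. Every row that is a codeword agrees with this table in $\kappa$ places, and hence everywhere. So the accepted array is a word.

Finally, raise all entries to the power $k-1$, using $O(\log k)$ multiplications. This fixes $0$ and $1$ and turns any other content into bits. The dealer and the workers that read its cables account for the factor $t$ in the cost.

\emph{(d)} Pad $n$ to a power of two and use (P2). A stage of the Bene\v{s} network maps the array $x$ to $x+c\cdot(x+x')$. Here $c$ is a constant array, the product is entrywise, and $x'$ is $x$ with one address bit flipped. The flip is either a rewiring of words or a lane exchange, so (a) applies.

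For a circuit, first reduce the fan-out to two. This gives size $O(n)$ and depth $O(d\log n)$. Keep the values of all nodes in one array. For each level, permute two copies of the array so that the operands $x,y$ of each gate are aligned with the position of that gate. Compute $c_0+c_1x+c_2y+c_3xy$ entrywise with constant arrays $c_i$, and use a constant mask to update the gates of that level. \hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:matrix}}\label{app:matrix}
For (a), divide the matrices into tiles with $N=\lceil\ell^{0.7}\rceil$ rows and $r_0=\lceil\ell^{0.1}\rceil$ columns. For (b), use a single tile with $N=r_0=u$. We treat one tile position at a time, for all instances.

Consider $b$ instances that share their words, with vectors $x_{ac}\in\F_2^N$ and tiles $M_{ac}$. For $a\le\kappa$, let $x_a(z)$ and $M_a(z)$ be the polynomials of degree less than $\kappa$ whose values at $\alpha_c$ are $x_{ac}$ and $M_{ac}$. As in Appendix~\ref{app:outer}, workers that decode column $j$ of the $N$ input words obtain the vectors $x_a(\alpha_j)$.

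The vector $x_a(z)M_a(z)$ has degree less than $2\kappa$, and its value at $\alpha_c$ is the desired product. It therefore suffices to perform the \emph{tasks}
\[
x_a(\alpha_j)\longmapsto x_a(\alpha_j)M_a(\alpha_j).
\]
Column encoding and a row bank then finish the computation as before. The matrices $M_a(\alpha_j)$ are known at design time.

For each fixed $j$, collect the tasks from all instances and divide them into batches with a common matrix. A batch has $N$ tasks in case (a) and a fixed power of $u$ tasks in case (b). One worker handles each batch by (P4). Products over $\F_k$ reduce to $\plog k$ products over $\F_2$. A task thus costs $\tO(N)$ in case (a) and $\tO(u^{1+\gamma})$ in case (b), and there are $k\kappa=O(b)$ tasks for every $b$ instances.

There are at most $k^{Nr_0}$ different matrices, so incomplete batches add $k^{Nr_0}\ell^{O(1)}$ gates. In both cases this is at most $\Lambda$.

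For our $b$ instances, regard all the decoding, batch and encoding workers that serve column $j$ as the $j$th member of one bank. Different members use disjoint gates. A member comprises $\ell^{O(1)}$ workers, so strength $O(\log\ell)$ makes its failure probability at most $\epsilon$. A batch worker that does not fail computes every task exactly, even if the inputs of its other tasks are wrong. The argument of Appendix~\ref{app:outer} therefore applies unchanged.

In case (a), we add the results of the $\lceil m/N\rceil\lceil r/r_0\rceil$ tiles lanewise. The total cost per instance is $\tO(m+mr/r_0)$. \hfill$\blacksquare$

\section{Proofs of Lemmas~\ref{lem:inner} and~\ref{lem:cluster}}\label{app:inner}
\subsection{The Code and Its Correction Rule}
Let $\Gamma_n$ be the $(n/2)\times n$ parity-check matrix of the graph in (P5). Starting from the message $x_0\in\F_2^v$, put $x_{i+1}=\Gamma_{v/2^i}x_i$ until we reach a vector $x_q$ of length $\sqrt v$. The kernel of $\Gamma_{2\sqrt v}$ has dimension at least $\sqrt v$. So there is a linear map from $x_q$ to a vector $z$ in this kernel that contains $x_q$ in fixed coordinates.

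The codeword is $(x_0,\dots,x_{q-1},z)$, of length $2v$. The sparse maps take $O(v)$ gates, and so does the dense map from $x_q$ to $z$.

Call each of $x_0,\dots,x_{q-1},z$ a \emph{level}. Every bit is a left vertex in $d$ checks of its own level. These checks compare $\Gamma x_i$ with $x_{i+1}$, or $\Gamma z$ with zero. The correction rule flips a bit if more than $d/2$ of these checks are violated. It is local and commutes with the addition of codewords.

Let $\alpha=\alpha_0/2$, and consider an error of weight $e\le\alpha\sqrt v$. Fix a level. Let $E$ and $E'$ be its sets of wrong bits before and after correction. Let $T$ be the set of its checks whose bit in the next level is wrong; for $z$ this set is empty.

Every $y\in E'$ has at least $d/2$ checks that belong to $T$ or contain a member of $E\setminus\{y\}$. Take $V\subseteq E'$ with $|V|\le e+1$, and put $U=E\cup V$. Then (P5) applies to $U$, so at most $d|U|/100$ edges from $U$ end at checks with more than one neighbor in $U$. At most $|T|$ other edges from $U$ end in $T$. Hence
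\[
\frac d2|V|\le\frac d{100}(|E|+|V|)+|T|,
\]
which gives $|V|\le(|E|+|T|)/49$.

This excludes $|V|=e+1$, so we may take $V=E'$. Each wrong bit is counted once in a set $E$ and at most once in a set $T$. Summing over the levels leaves at most $2e/49\le e/20$ errors. \hfill$\blacksquare$

\subsection{Clusters of Wrong Sites}
Append the $\log v$ decoding rounds to the network as steps without faults. Join each site to the sites on which its circuit depends. This graph has bounded degree $\Delta$. Put $M=\lfloor\alpha\sqrt v/(2\Delta)\rfloor$.

At most $(e\Delta)^j$ connected sets of size $j$ contain a given site, where $e$ is now Euler's number. In a given set of size $j$, at least half of the sites are faulty with probability at most $2^j(O(\epsilon))^{j/2}$. So, for small $\epsilon$ and outside an event of probability $n2^{-M}$, every connected set of size at least $M$ has fewer than half of its sites faulty. Assume this from now on.

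Add the sites one at a time in topological order, and follow the connected components of wrong sites. Let $W$ be a component at some moment, with $|W|\le\Delta M$. If a site of $W$ is not faulty, it is a step site, and all wrong sites that it reads belong to $W$. It would therefore still be wrong if only the sites of $W$ were wrong. The error that $W$ contributes to the input of a step has weight at most $2|W|\le\alpha\sqrt v$. Lemma~\ref{lem:inner} now gives, for every step,
\begin{multline}\label{eq:contract}
\#\{\text{nonfaulty sites of $W$ that it produces}\}\\
\le\tfrac1{20}\,\#\{\text{occurrences of sites of $W$ in its input}\}.
\end{multline}
Each site is read at most twice. Summing over the steps shows that at most $|W|/10$ sites of $W$ are not faulty.

A new site merges at most $\Delta$ components. The first component to reach size $M$ would thus have size at most $\Delta M$, and at least nine tenths of its sites would be faulty. This contradicts our assumption, so all components have size less than $M$.

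Suppose that a site of the last decoding round were wrong. Applying \eqref{eq:contract} backward through the $\log v$ decoding rounds would show that its component has at least $20^{\log v}>M$ sites, which is impossible. The lemma follows with $\beta=\alpha/(4\Delta)$. \hfill$\blacksquare$

\end{document}
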